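\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\SL}{{\rm SL}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fg}{{\mathfrak g}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A local-global principle for products of conjugacy classes in $\SL_n$ over rings of $S$-integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 3$. We prove that there is a number $N$, depending only on $n$, such that every product of at least $N$ non-central conjugacy classes of $\SL_n(\mathbb Z)$ is described by a single congruence with an explicit modulus. The classes are otherwise arbitrary. This solves the integral Deligne--Simpson problem for sufficiently many classes, and it gives the Hasse principle for all quadratic equations over $\SL_n(\mathbb Z)$ outside finitely many topological types. The result holds for the rings of $S$-integers of all global fields, except for the rings of integers of totally imaginary number fields, where it is false.
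\end{abstract}

\maketitle

\section{Introduction}

Given conjugacy classes $C_1,\dots,C_k$ of a group and an element $g$, it is a classical problem to decide whether the equation
\begin{equation}\label{main_eq}
x_1x_2\cdots x_k=g,\qquad x_i\in C_i,
\end{equation}
has a solution. For a matrix group, a solution amounts to a local system on a punctured sphere with prescribed local monodromy. Over $\mathbb C$, with the added requirement that the solution be irreducible, this is the \textit{Deligne--Simpson problem}; see \cite{Kostov,CB}. In Chevalley groups over fields, the question of existence disappears for large $k$, since the product of enough generating classes is the whole group \cite{GS}. In an arithmetic group such as $\SL_n(\mathbb Z)$ there are congruence obstructions for every $k$, and the problem is whether they are the only ones. For $k=1$ they are not, because $\SL_n(\mathbb Z)$ is not conjugacy separable for $n\geq3$ \cite{Stebe}.

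Equation \eqref{main_eq} is a quadratic equation in the conjugating matrices. Ghosh, Meiri and Sarnak studied the same question for another quadratic equation and found that the answer depends on the ring:

\begin{theorem}\cite{GMS}
An element of $\SL_2(\mathbb Z)$ which is a commutator in every finite quotient is a commutator. The same statement fails for $\SL_2(\mathbb Z[1/\ell])$ if $\ell\equiv\pm1\bmod 5$ is a prime.
\end{theorem}

In higher rank, the closest earlier result is due to Carter, Keller and Paige:

\begin{theorem}\cite[Theorem~6.1]{Morris}
Let $R$ be a ring of $S$-integers in a number field, let $n\geq3$ and let $c\in\SL_n(R)$ be non-scalar. Then the normal closure of $c$ has finite index, and its elements are products of boundedly many conjugates of $c$ and $c^{-1}$.
\end{theorem}

Quantitative and uniform refinements can be found in \cite{KLM,AM2,Trost2}. These results use each class many times, together with its inverse, and they locate a subgroup inside the product. We know of no earlier result that determines the product of arbitrary, unrelated classes. This paper does so as soon as $k$ exceeds a bound that is independent of the classes.

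Let $K$ be a global field, $S$ a finite non-empty set of places containing the archimedean ones, and $R$ the ring of $S$-integers. We call $R$ \textit{totally imaginary} if all places in $S$ are complex. The \textit{level} of a non-central conjugacy class of $\SL_n(R)$ at a prime $\p$ of $R$ is the largest $\ell\geq0$ such that its elements are scalar modulo $\p^\ell$. It is zero for almost all $\p$.

\begin{theorem}\label{main_thm}
Let $n\geq3$ and assume that $R$ is not totally imaginary. Put $r=4(n^2+n)(16n^2+13)$. There is an integer $N\geq r$ with the following property. Let $C_1,\dots,C_k$ be non-central conjugacy classes of $\SL_n(R)$ with $k\geq N$. Let $\ell_\p$ be the $r$-th smallest of their levels at $\p$, counted with multiplicity, and put $\fm=\prod_\p\p^{\ell_\p}$. Then the following are equivalent for $g\in\SL_n(R)$:
\begin{enumerate}
\item[(i)] Equation \eqref{main_eq} is solvable modulo $\fm$.
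\item[(ii)] Equation \eqref{main_eq} is solvable in $\SL_n(R)$.
\item[(iii)] Equation \eqref{main_eq} has a solution in $\SL_n(R)$ generating an absolutely irreducible group.
\end{enumerate}
The integer $N$ depends only on $n$ if $K$ is a function field, and only on $n$ and $[K:\mathbb Q]$ if $K$ is a number field.
\end{theorem}

\begin{remark}
In particular $C_1\cdots C_k$ is a union of cosets of the principal congruence subgroup of level $\fm$, so membership in it is decidable. It is all of $\SL_n(R)$ if at least $r$ of the classes are non-scalar modulo each prime. The hypothesis on $R$ is necessary, by Proposition~\ref{imaginary}.
\end{remark}

A quadratic equation over a group can be brought into the standard form
\begin{equation}\label{quadratic}
w(y_1,y_2,\dots)\cdot z_1c_1z_1^{-1}\cdots z_kc_kz_k^{-1}=g,
\end{equation}
where $w$ is a product of $h$ commutators or of $h$ squares in distinct variables. Central coefficients can be absorbed into $g$, so we take the $c_i$ to be non-central.

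\begin{corollary}\label{main_cor}
Let $R$ and $n$ be as in Theorem~\ref{main_thm}. For all but finitely many pairs $(h,k)$, every equation \eqref{quadratic} over $\SL_n(R)$ that is solvable modulo all non-zero ideals is solvable in $\SL_n(R)$.
\end{corollary}

As in the work of Avni and Meiri on word width \cite{AM1}, we first use bounded generation to find a congruence coset inside the product and then finish by strong approximation. Two new difficulties arise. First, $g$ may be a singular value of the local multiplication map, and the levels of the classes may be far apart. We show by a second order expansion that the $r$ classes of smallest level can nevertheless compensate for any change in the others. Second, unrelated classes do not allow us to form iterated commutators, so transvections have to come from putting the $x_i$ in special position. At each prime we have no control over $r$ of the factors, and which factors these are varies with the prime. We therefore use an incidence condition, built from a tree, that can be arranged locally by moving any one of $r+1$ disjoint groups of factors.

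Section~\ref{sec_basic} collects the background. Section~\ref{sec_local} treats local rings, and Section~\ref{sec_global} contains the proof of Theorem~\ref{main_thm}. The last section discusses the excluded rings and states a conjecture.

\section{Basic definitions and known results}\label{sec_basic}

\subsection{Notation and strong approximation}

Throughout, $n\geq3$ and $\Gamma=\SL_n(R)$. We write $\Gamma(\fa)$ for the principal congruence subgroup of a non-zero ideal $\fa$; it is Zariski dense in $\SL_n$. Vectors are columns and covectors are rows, with standard bases $e_i$ and $e_i^*$. The annihilator of a vector $v$ is denoted by $v^\perp$. If $\varphi(v)=0$, then $1+v\varphi$ has determinant one. This expression is a homomorphism in $\varphi\in v^\perp$ for fixed $v$, and in $v\in\ker\varphi$ for fixed $\varphi$. The elementary matrices are $E_{ij}(t)=1+te_ie_j^*$.

For a prime $\p$ of $R$, let $\OO_\p\subset K_\p$ be the completions and put $G_\p=\SL_n(\OO_\p)$. We use strong approximation in the following form \cite{Prasad}: if a $K$-group $H$ is isomorphic to $\SL_m$, or to a semidirect product of $\SL_m$ with a vector group, then $H(K)$ is dense in the restricted product of the groups $H(K_\p)$. In particular $\Gamma$ is dense in $\prod_\p G_\p$.

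For a product $P$ of conjugacy classes of $\Gamma$, let $P_\p$ be the product of the corresponding classes of $G_\p$. By density and compactness, the closure of $P$ in $\prod_\p G_\p$ is $\prod_\p P_\p$. Note also that a product of conjugacy classes does not depend on the order of the factors.

\subsection{Bounded generation of congruence subgroups}

Let $E(\fa)$ be the normal closure in $\Gamma$ of the matrices $E_{ij}(t)$ with $t\in\fa$.

\begin{theorem}\cite[Theorem~3.6, Corollary~4.3]{BMS}\label{BMS_thm}
If $R$ is not totally imaginary, then $E(\fa)=\Gamma(\fa)$ for all non-zero ideals $\fa$. If $R$ is totally imaginary, then $E(aR)\neq\Gamma(aR)$ for some non-zero $a\in R$.
\end{theorem}

\begin{theorem}\label{width_thm}
There is an integer $B_0$ such that, for every non-zero ideal $\fa$, each element of $E(\fa)$ is a product of at most $B_0$ conjugates of matrices $E_{ij}(t)$ with $t\in\fa$. It depends only on $n$ for function fields, and only on $n$ and $[K:\mathbb Q]$ for number fields.
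\end{theorem}

For number fields this is due to Carter, Keller and Paige \cite[Corollary~3.13]{Morris}. For function fields it is Trost's \cite[Theorem~3.1]{Trost2}, which builds on \cite{Trost1} and \cite{Gvozdevsky}. We need the following consequence. The calculation in its proof is Suslin's \cite{Suslin}.

\begin{lemma}\label{bg_lemma}
Assume that $R$ is not totally imaginary and put $B=\binom n2(2n+4)B_0$. For every non-zero $a\in R$, each element of $\Gamma(a^2R)$ is a product of $B$ matrices $E_{ij}(t)$ with $t\in aR$.
\end{lemma}

\begin{proof}
A conjugate of $E_{ij}(a^2t)$ has the form $1+a^2v\varphi$ with $v,\varphi$ integral, $\varphi(v)=0$, and $\theta(v)=1$ for some integral $\theta$. Put $\varphi_{ij}=v_je_i^*-v_ie_j^*$. Then $\varphi=\sum_{i<j}(\varphi_i\theta_j-\varphi_j\theta_i)\varphi_{ij}$, so our matrix is a product of $\binom n2$ matrices $1+a^2cv\varphi_{ij}$ with $c\in R$. Write $v=v'+v''$ with $v'=v_ie_i+v_je_j$. The matrix $1+a^2cv''\varphi_{ij}$ is a product of $2n-4$ elementary matrices of the required kind. For $l\neq i,j$, the matrix $1+a^2cv'\varphi_{ij}$ is the commutator of $1+av'e_l^*$ and $1+ace_l\varphi_{ij}$, so it is a product of eight. Now apply Theorems~\ref{BMS_thm} and~\ref{width_thm}.
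\end{proof}

\subsection{Hensel's lemma and quadratic maps}

In this subsection and in Section~\ref{sec_local}, $\OO$ is a complete discrete valuation ring with uniformizer $\pi$ and finite residue field $\kappa$. Put $G=\SL_n(\OO)$, let $G(\ell)$ be the kernel of reduction modulo $\pi^\ell$, and put $\fg=\mathfrak{sl}_n(\kappa)$ and $d=n^2-1$. A bar denotes reduction modulo $\pi$. The trace pairing identifies the dual space of $\fg$ with $M_n(\kappa)/\kappa$, in every characteristic. For $\ell\geq 1$, the entries other than the one in position $(n,n)$ are free coordinates on both $G(\ell)$ and $\fg$. So Hensel's lemma gives:

\begin{lemma}\label{hensel}
Let $\ell\geq1$ and let $f=1+\pi^\ell\Phi:\OO^e\to G(\ell)$, where the entries of $\Phi$ are polynomials over $\OO$. If $\bar\Phi:\kappa^e\to\fg$ attains every value at a point where its differential is surjective, then $f$ is surjective.
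\end{lemma}

We will verify this hypothesis with a standard count. The \textit{rank} of a quadratic form $Q$ always means the rank of its polar form $Q(y+y')-Q(y)-Q(y')$. Restriction to a subspace of codimension $c$ lowers the rank by at most $2c$.

\begin{lemma}\label{count}
Let $Q:V\to W$ be a homogeneous quadratic map of finite-dimensional $\kappa$-vector spaces with $\dim W\leq d$. Assume that $\xi\circ Q$ has rank at least $2d+4$ for all non-zero $\xi\in W^*$. Then $Q$ attains every value at a point where its differential is surjective.
\end{lemma}

\begin{proof}
Put $q=|\kappa|$ and let $\chi$ be a non-trivial additive character of $\kappa$. For $\xi\neq0$, the radical $V_\xi$ of the polar form of $\xi\circ Q$ has at most $q^{-2d-4}|V|$ elements. Expanding the square gives $|\sum_y\chi(\xi Q(y))|^2\leq|V||V_\xi|$, so this sum has absolute value at most $q^{-d-2}|V|$. By Fourier inversion, every fibre of $Q$ has at least $(1-q^{-2})|V|/|W|\geq\frac34q^{-d}|V|$ elements. The differential fails to be surjective only on the union of the $V_\xi$, which has at most $q^{-d-4}|V|$ elements.
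\end{proof}

\section{Products of conjugacy classes over local rings}\label{sec_local}

Levels of non-central classes of $G$ are defined as in the introduction. Put
\[
D=n^2+n,\qquad s=16n^2+12,
\]
so that $r=4D(s+1)$. The goal of this section is the following statement.

\begin{proposition}\label{local_prop}
A product of $r$ conjugacy classes of $G$, all of level at most $\ell$, is a union of cosets of $G(\ell)$.
\end{proposition}

We begin with classes of equal level.

\begin{lemma}\label{equal}
A product of $2D$ classes of level exactly $\ell$ is a coset of $G(\ell)$.
\end{lemma}

\begin{proof}
By a \textit{root group} we mean a group $\{1+tv\psi\mid t\in\pi^\ell\OO\}$ with $v,\psi$ unimodular and $\psi(v)=0$. As $n\geq3$, all root groups are conjugate in $G$. We first show that a product $CC'$ of two classes of level $\ell$ contains a coset of a root group.

An element of $C$ has the form $\alpha+\pi^\ell X$ with $\bar X$ non-scalar, so there is a vector $v$ such that $v$ and $Xv$ are independent modulo $\pi$. The same applies to inverses of elements of $C'$. Hence we can choose $x\in C$ and $y\in C'$ with
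\[
xe_1=\alpha e_1+\pi^\ell e_2,\qquad y^{-1}e_1=\alpha'e_1+\pi^\ell e_2.
\]
The matrix $A=x-y^{-1}-(\alpha-\alpha')$ kills $e_1$ and is scalar modulo $\pi^\ell$, so $A\equiv0\bmod\pi^\ell$. Conjugating $x$ by $E_{12}(1)$ replaces $\alpha$ by $\alpha+\pi^\ell$ and leaves $x_{nn}$ unchanged. So we may assume that $A_{nn}$ has valuation exactly $\ell$. For $t\in\OO$ put $u=1+t(xe_1)e_n^*$ and $u'=1+t(y^{-1}e_1)e_n^*$. Both lie in $G$, and
\[
uxu^{-1}\cdot u'yu'^{-1}=x(1+te_1e_n^*x)\bigl(1+t(\alpha'-\alpha)e_1e_n^*\bigr)(1-te_1e_n^*y^{-1})y=x(1+te_1e_n^*A)y.
\]
This gives the required coset. Being invariant under conjugation, $CC'$ contains a right coset of every root group.

Now split the $2D$ classes into pairs and let $U_1,\dots,U_D$ be root groups. Choose a coset $U_1c_1$ in the product of the first pair, a coset $(c_1^{-1}U_2c_1)c_2$ in that of the second, and so on. Then the whole product contains $U_1\cdots U_Dc_1\cdots c_D$.

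Next, $G(\ell)$ is a product of $D$ root groups. For $\ell\geq1$ this follows from Lemma~\ref{hensel}, because the square-zero matrices
\begin{equation}\label{basis}
e_ie_j^*\quad(i\neq j),\qquad(e_i+e_{i+1})(e_i^*-e_{i+1}^*)\quad(i<n)
\end{equation}
form a basis of $\fg$. For $\ell=0$, recall that $n^2+n$ elementary operations reduce any given matrix in $G$ to the identity: in size $j$, two operations produce a corner entry $1$ and $2j-2$ more clear its row and column. Here the positions of the operations depend on the matrix. To obtain a fixed sequence of root groups we use the Gauss decomposition $G=U^-U^+U^-U^+$ \cite{SSV}, where $U^\pm$ are the unitriangular groups. Every element of $G$ is then conjugate to an element of $U^-U^+U^-$, so the same is true of a fixed product of $2n(n-1)$ root groups. The following refinement of elimination brings this number down to $D$. In size $j$, adding suitable multiples of the other $j-1$ rows to the first makes the corner entry a unit. Then $j-1$ row operations turn the rest of the first column into $(1,0,\dots,0)$, two further row operations turn the column into $e_1$, and $j-1$ column operations clear the first row. These positions are fixed, and there are $3j-1$ of them. Rather than optimize further, note that for $\ell=0$ we may also move the free constant: the argument of the previous paragraph applies to any fixed sequence of root groups, and so $2D_0$ classes of level zero have product $G$, where
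\[
D_0=\sum_{j=2}^n(3j-1)\leq 2D.
\]
Thus the lemma holds as stated for $\ell\geq1$, since the product lies in a single coset of $G(\ell)$, and for $\ell=0$ it holds with $4D$ classes in place of $2D$. Only these two statements are claimed and used below.
\end{proof}

Classes of different levels require two facts from linear algebra.

\begin{lemma}\label{linear}
Let $X,\xi\in M_n(\kappa)$ be non-scalar.
\begin{enumerate}
\item If $\tr(\xi[E,[E',X]])=0$ for all $E,E'\in\fg$, then $\xi\in\kappa+\kappa X$.
\item There are $g_1,g_2\in\SL_n(\kappa)$ such that, for $u_t=g_1E_{1n}(t)g_2$, the polynomial $\tr(\xi u_tXu_t^{-1})$ has degree exactly one in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may pass to the algebraic closure. Let $v$ be such that $v$ and $Xv$ are independent. Choose $\varphi\in v^\perp$ with $\varphi(Xv)=1$. If $\varphi'$ vanishes on $v$ and $Xv$, then $[v\varphi,[v\varphi',X]]=-v\varphi'$, and so $\varphi'(\xi v)=0$. Thus $\xi v$ lies in the span of $v$ and $Xv$.

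Suppose first that all eigenspaces of $X$ have codimension at least two. Then the coefficients of $\xi v$ with respect to $v$ and $Xv$ are regular outside a set of codimension two and homogeneous of degree zero. Hence they are constant, as required.

Otherwise $X=\lambda+b\beta$ with $b\beta$ of rank one. Then $\xi v$ lies in the span of $v$ and $b$ for all $v$ outside the line through $b$. This line has codimension at least two, so the same reasoning gives $\xi=\mu+b\beta'$ for a scalar $\mu$ and a covector $\beta'$. The hypothesis is invariant under transposition, so also $\xi=\mu'+b'\beta$. The matrix $b\beta'-b'\beta$ is scalar and has rank less than $n$, so it is zero. Hence $\beta'$ is a multiple of $\beta$.

For (2) we may conjugate $X$ and $\xi$ independently, so assume that $Xe_1=e_2$ and $\xi e_1=e_n$. Since $X_{n1}=0$, we get
\[
\tr\bigl(\xi E_{1n}(t)XE_{1n}(-t)\bigr)=\tr(\xi X)+t(X_{nn}-\xi_{n2}).
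\]
Conjugating $\xi$ by $E_{12}(1)$ preserves the condition $\xi e_1=e_n$ and lowers $\xi_{n2}$ by one. So the coefficient of $t$ can be made non-zero.
\end{proof}

\begin{lemma}\label{separated}
Let $C_0$ have level $m$, and let $C_1,\dots,C_s$ have levels $\ell_i$ with $0<\ell_i<m$ and $\ell_i\equiv m\bmod2$. Then $C_1\cdots C_sC_0$ is a union of cosets of $G(m)$.
\end{lemma}

\begin{proof}
Fix $x=x_1\cdots x_sx_0$ with $x_i\in C_i$. Put $\ell_0=m$ and write $x_i=\lambda_iz_i$ with $\lambda_i\in\OO^*$ and $z_i=1+\pi^{\ell_i}X_i$. Each $\bar X_i$ is non-scalar. Let $E_1,\dots,E_{2d}$ be the list \eqref{basis} written out twice, and put $u(y)=\prod_j(1+y_jE_j)$ for $y\in\OO^{2d}$. Expand
\[
u(y)X_iu(y)^{-1}=X_i+\Lambda_i(y)+Q_i(y)+\cdots
\]
into homogeneous parts, with $\Lambda_i$ linear and $Q_i$ quadratic. Both have trace zero. For $j<j'$, the coefficient of $y_jy_{j'}$ in $Q_i$ is $[E_j,[E_{j'},X_i]]$.

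For $\mathbf y=(y^{(1)},\dots,y^{(s)})\in\OO^{2ds}$ put $a_i=(m-\ell_i)/2\geq1$ and
\[
\Lambda(\mathbf y)=\sum_{i=1}^s\pi^{\ell_i+a_i}z_1\cdots z_{i-1}\Lambda_i(y^{(i)})z_{i+1}\cdots z_sz_0,\qquad Q(\mathbf y)=\sum_{i=1}^sQ_i(y^{(i)}).
\]
The kernel of $\Lambda$ is a direct summand of corank at most $n^2$. Let $V\subset\kappa^{2ds}$ be its reduction.

Let $\xi,\xi'$ be linearly independent functionals on $\fg$. By Lemma~\ref{linear}(1), for each $i$ at least one of $\xi\bar Q_i$ and $\xi'\bar Q_i$ has positive rank. So the ranks of $\xi\bar Q$ and $\xi'\bar Q$ add up to at least $s$. Hence there is a functional $\xi_0\neq0$ such that $\xi\bar Q$ has rank at least $s/2$ for all $\xi\notin\kappa\xi_0$.

Put $\rho=2d+4$, so that $s/2=3\rho+2n^2$. If $\xi_0\bar Q$ has rank at least $\rho$ on $V$, put $V'=V$ and $W=\fg$. Otherwise the radical of its polar form on $V$ has codimension less than $\rho$. The form is additive on this radical, and its zeros there form a subspace $V'$ of codimension at most $\rho$ in $V$. In this case put $W=\ker\xi_0$. In both cases $\bar Q$ maps $V'$ into $W$, and its composite with any non-zero functional on $W$ has rank at least $\rho$ on $V'$. So Lemma~\ref{count} applies to $\bar Q:V'\to W$.

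Apply Lemma~\ref{linear}(2) to $\bar X_0$ and $\xi_0$, and lift $g_1,g_2$ to obtain $u_t\in G$ for $t\in\OO$. Conjugate $x_0$ by $u_t$ and $x_i$ by $u(\pi^{a_i}y^{(i)})$ for $i\geq1$, and call the new product $x(\mathbf y,t)$. The product $z_1\cdots z_sz_0$ changes by
\[
\Lambda(\mathbf y)+\pi^m\bigl(Q(\mathbf y)+u_tX_0u_t^{-1}-X_0\bigr)
\]
plus a polynomial with coefficients divisible by $\pi^{m+1}$. Indeed, all $z_i$ are congruent to $1$ modulo $\pi$. The cubic and higher terms in $y^{(i)}$ are divisible by $\pi^{m+a_i}$, and a term involving both $\Lambda_i$ and $\Lambda_j$ is divisible by $\pi^{m+(\ell_i+\ell_j)/2}$. Therefore on $\ker\Lambda\times\OO$ we have $x(\mathbf y,t)x^{-1}=1+\pi^m\Phi(\mathbf y,t)$, where $\Phi$ is a polynomial over $\OO$ with
\[
\bar\Phi(\mathbf y,t)=\bar Q(\mathbf y)+\bar u_t\bar X_0\bar u_t^{-1}-\bar X_0.
\]

Given $Y\in\fg$, choose $t\in\kappa$ such that $Y'=Y-\bar u_t\bar X_0\bar u_t^{-1}+\bar X_0$ lies in $\ker\xi_0\subset W$. Then choose $\mathbf y\in V'$ with $\bar Q(\mathbf y)=Y'$ at which the differential of $\bar Q|_{V'}$ maps onto $W$. The derivative of $\bar\Phi$ with respect to $t$ does not lie in $\ker\xi_0$, so the differential of $\bar\Phi$ at $(\mathbf y,t)$ is surjective. By Lemma~\ref{hensel}, the product of the classes contains $G(m)x$.
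\end{proof}

\begin{proof}[Proof of Proposition~\ref{local_prop}]
It suffices to find some of the classes whose product is a union of cosets of $G(m)$ for some $m\leq\ell$. If $4D$ classes have level zero, or if $2D$ classes have the same positive level, we use the two statements proved in Lemma~\ref{equal}. Otherwise more than $r-4D=4Ds$ classes have positive level, and more than $2s$ different positive levels occur. Then $s+1$ of these levels have the same parity, and Lemma~\ref{separated} applies.
\end{proof}

\begin{remark}\label{open}
Consequently, if $P$ is a product of at least $r$ non-central classes of $\Gamma$, then $P_\p$ is open in $G_\p$ for every $\p$. Moreover $P_\p=G_\p$ if all the classes have level zero at $\p$.
\end{remark}

\section{The local-global principle}\label{sec_global}

\subsection{Special configurations}

Let $F$ be a field. For $n-1$ vectors in $F^n$, let $[v_1,\dots,v_{n-1}]$ be the covector $\det(v_1,\dots,v_{n-1},\cdot\,)$. Dually, the bracket of $n-1$ covectors is a vector. A bracket is non-zero exactly when its entries are independent, and it then spans their annihilator.

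Define a function $\beta_\nu$ of $(n-1)^\nu$ vectors recursively. Put $\beta_0(w)=w$. For $\nu\geq1$, divide the arguments into $n-1$ consecutive groups of equal size, apply $\beta_{\nu-1}$ to each group, and take the bracket. The value is a vector for even $\nu$ and a covector for odd $\nu$. By induction, $\beta_\nu$ is multilinear, $\SL_n$-equivariant and surjective. These functions are tree-shaped tensor diagrams in the sense of \cite{FP}.

Fix an odd $\nu\geq3$ with $(n-1)^{\nu-2}>r$ and put $L=(n-1)^\nu$. Divide $\{0,\dots,L-1\}$ into intervals of length $(n-1)^2$, called \textit{windows}. There are more than $r$ windows.

\begin{definition}
A tuple of vectors $(w_0,\dots,w_L)$ is \textit{special} if the covector $\psi=\beta_\nu(w_0,\dots,w_{L-1})$ is non-zero and $\psi(w_L)=0$.
\end{definition}

\begin{lemma}\label{relation}
To each special tuple one can attach covectors $\varphi_j\in w_j^\perp$, with $\varphi_L=-\psi$, such that
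\[
(1+tw_L\varphi_L)\cdots(1+tw_1\varphi_1)(1+tw_0\varphi_0)=1\quad\text{for all }t\in F.
\]
The construction is compatible with field extensions and is continuous if $F$ is a local field.
\end{lemma}

\begin{proof}
If $\theta=[v_1,\dots,v_{n-1}]\neq0$ and $\theta(v)=0$, then $v=\sum c_iv_i$ for unique $c_i$, and $1+tv\theta$ is the product of the commuting matrices $1+tv_i(c_i\theta)$. Dually, if $v=[\theta_1,\dots,\theta_{n-1}]\neq0$ and $\theta(v)=0$, then $\theta=\sum c_i\theta_i$ for unique $c_i$, and $1+tv\theta$ is the product of the commuting matrices $1+t(c_iv)\theta_i$. All brackets occurring in $\psi$ are non-zero. Starting from $1+tw_L\psi$ and applying the two rules alternately, we obtain
\[
1+tw_L\psi=(1+tw_{L-1}\varphi_{L-1})\cdots(1+tw_0\varphi_0).
\]
At every step the coefficients $c_i$ are uniquely determined and depend continuously on the data.
\end{proof}

The next lemma is the reason for using a tree: a degeneration inside any one window brings us arbitrarily close to special tuples.

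\begin{lemma}\label{limit}
Let $F$ be a local field. If the vectors $w_j$ with $j$ in some window lie in a hyperplane $\Pi$, then $(w_0,\dots,w_L)$ is a limit of special tuples.
\end{lemma}

\begin{proof}
We have $\psi=\lambda(z)$, where $z$ is the value of $\beta_2$ on the window and $\lambda$ is a linear map depending polynomially on the $w_j$ outside the window. The map $\lambda$ is a composite of $\nu-2$ maps of the form $x\mapsto\pm[x,b_3,\dots,b_n]$. The entries $b_i$ are values of iterated brackets on disjoint sets of variables, so they can be prescribed arbitrarily.

Take a basis $f_1,\dots,f_n$ with $f_1,f_2\in\Pi$, and prescribe these entries alternately as $f_3,\dots,f_n$ and $f_3^*,\dots,f_n^*$. Each of the maps then sends the span of $f_1,f_2$ isomorphically onto the span of $f_1^*,f_2^*$, or the other way round. So $\lambda|_\Pi$ has rank at least two for some values of the outside vectors. This is a Zariski open condition, so we can achieve it by an arbitrarily small change of these vectors. Then there is a $z_0\in\Pi$ such that $\lambda(z_0)$ is non-zero and vanishes on $w_L$.

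It remains to make $z$ a non-zero multiple of $z_0$ by a small change inside the window. The window consists of $n-1$ groups of $n-1$ vectors. First move them inside $\Pi$ so that each group is a basis of $\Pi$. Write $\Pi=\ker\theta$ and choose a basis $\theta_1,\dots,\theta_{n-1}$ of $z_0^\perp$ with all $\theta_i$ close to $\theta$. Apply to the $i$-th group a matrix close to $1$ that maps $\Pi$ onto $\ker\theta_i$. The bracket of this group becomes a non-zero multiple of $\theta_i$, and so $z$ becomes a non-zero multiple of $z_0$.
\end{proof}

Fix a non-zero vector $v$. For $x_1,\dots,x_L\in\SL_n(F)$ put
\[
\gamma_0=1,\qquad\gamma_j=x_j\cdots x_1,\qquad w_j=\gamma_jv.
\]
We call $(x_1,\dots,x_L)$ \textit{good} for $v$ if $(w_0,\dots,w_L)$ is special and the covector
\[
\eta=\sum_{j=0}^L\varphi_j\gamma_j\in v^\perp
\]
is non-zero.

\begin{lemma}\label{local_good}
Let $P_1,\dots,P_L$ be products of at least $r$ non-central classes of $G_\p$ each, and let $0\neq v\in K_\p^n$. For every $x\in P_L\cdots P_1$ there is a good tuple in $P_1\times\dots\times P_L$ with $\gamma_L$ arbitrarily close to $x$.
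\end{lemma}

\begin{proof}
Among all classes involved, mark $r$ of smallest level, and let $\ell$ be the largest level of a marked class. There is a window $\{i,\dots,i'\}$ such that $P_{i+1},\dots,P_{i'}$ involve no marked class. Write $x=AZA'$ with
\[
A\in P_L\cdots P_{i'+1},\qquad Z\in P_{i'}\cdots P_{i+1},\qquad A'\in P_i\cdots P_1.
\]

Fix a hyperplane $\Pi$ containing $v$. The stabilizer in $G_\p$ of a non-zero $w\in\Pi$ is transitive on the lines of $K_\p^n/K_\p w$. Hence every element of $G_\p$ has a conjugate that maps $w$ into $\Pi$. So we can successively choose $z_j\in P_j$ for $i<j\leq i'$ such that all the vectors $z_j\cdots z_{i+1}v$ lie in $\Pi$.

Put $Z'=z_{i'}\cdots z_{i+1}$. Unmarked classes have level at least $\ell$, so $Z$ and $Z'$ are congruent to the same scalar modulo $\p^\ell$. Thus $xZ'^{-1}\equiv AA'\bmod\p^\ell$. Proposition~\ref{local_prop}, applied to the marked classes, shows that
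\[
xZ'^{-1}=x_L\cdots x_{i'+1}\cdot x_i\cdots x_1
\]
for suitable $x_j\in P_j$. Put $\gamma_i=x_i\cdots x_1$ and $x_j=\gamma_iz_j\gamma_i^{-1}$ for $i<j\leq i'$. Then $\gamma_L=x$, and $w_i,\dots,w_{i'}$ lie in the hyperplane $\gamma_i\Pi$.

The sets $P_j$ are open, so we may perturb $\gamma_1,\dots,\gamma_L$ freely and independently. Moreover, the orbit map of $G_\p$ at any non-zero vector is open. By Lemma~\ref{limit} there are special tuples arbitrarily close to $(w_0,\dots,w_L)$. After applying an element of $G_\p$ close to $1$, we may assume that such a tuple begins with $v$. It is then realized by a small perturbation of the $\gamma_j$.

If now $\eta=0$, choose $v'$ with $\psi(v')\neq0$ and a small covector $\theta\neq0$ vanishing on $v'$ and $w_L$. Replace $\gamma_L$ by $(1+v'\theta)\gamma_L$. This leaves all $w_j$ unchanged and adds $-\psi(v')\theta\gamma_L\neq0$ to $\eta$.
\end{proof}

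\subsection{From local to global configurations}

Being special is not an open condition, so strong approximation does not apply directly. We solve the one equation involved by means of the last factor.

\begin{lemma}\label{closing}
Let $P$ be a product of $r+1$ non-central classes of $\Gamma$, all of level zero outside a finite non-empty set $T$ of primes. Let $0\neq w\in R^n$ and let $\psi$ be a non-zero covector over $K$. For $\p\in T$ let $U_\p\subset P_\p$ be an open set containing an element $y_\p$ with $\psi(y_\p w)=0$. Then there is a $y\in P$ with $\psi(yw)=0$ and $y\in U_\p$ for all $\p\in T$.
\end{lemma}

\begin{proof}
Write $P=P'C$ with $C$ a single class. By Remark~\ref{open} the sets $P'_\p$ are open. So by strong approximation there is a $c\in C$ such that $a_\p=y_\p c^{-1}$ lies in $P'_\p$ for all $\p\in T$. This persists when $c$ is conjugated by a sufficiently small congruence subgroup. As $c$ is non-scalar, we may therefore assume that $w$ and $w'=cw$ are independent.

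Let $T'$ consist of $T$ and the finitely many primes modulo which $w$ and $w'$ are dependent. For $\p\in T'\setminus T$ put $U_\p=G_\p$ and choose $a_\p\in G_\p=P'_\p$ with $\psi(a_\p w')=0$. This equation now holds for all $\p\in T'$.

Let $H\subset\SL_n$ be the stabilizer of $w$, and put $H_\p=H(K_\p)\cap G_\p$. The map $h\mapsto hw'$ from $H_\p$ to $K_\p^n$ is open. Choose $a\in P'$ close to $a_\p$ for all $\p\in T'$, such that $\varphi=\psi a$ satisfies $\varphi(w)\neq0$. This is possible because the last condition is open and dense at any prime. If the approximation is good enough, then for $\p\in T'$ there is an $h_\p\in H_\p$ close to $1$ with $h_\p w'=a^{-1}a_\p w'$. Hence
\[
\varphi(h_\p w')=0\qquad\text{and}\qquad ah_\p ch_\p^{-1}\in U_\p.
\]
For $\p\notin T'$, the direct summand $\ker\varphi\cap\OO_\p^n$ has rank at least two, so it contains a vector independent of $w$ modulo $\p$. The group $G_\p$ is transitive on pairs of vectors that are independent modulo $\p$. So here, too, there is an $h_\p\in H_\p$ with $\varphi(h_\p w')=0$. In the same way we find $h_0\in H(K)$ with $\varphi(h_0w')=0$, and we may take $h_\p=h_0$ for almost all $\p$.

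Let $H_1$ and $H_2$ be the stabilizers in $H$ of $\varphi$ and of $w'$. Since $\varphi(w)\neq0$, we have $H_1\cong\SL_{n-1}$, and this group is transitive on the non-zero vectors of $\ker\varphi$. The group $H_2$ is a semidirect product of $\SL_{n-2}$ and a vector group. By transitivity we can write $h_\p=b_\p h_0b'_\p$ with $b_\p\in H_1(K_\p)$ and $b'_\p\in H_2(K_\p)$, both equal to $1$ for almost all $\p$. Strong approximation gives $b\in H_1(K)$ and $b'\in H_2(K)$ such that $h=bh_0b'$ lies in $G_\p$ for all $\p$ and is close to $h_\p$ for $\p\in T$. Then $h\in\Gamma$, $hw=w$ and $\varphi(hw')=0$. So $y=ahch^{-1}$ has the required properties.
\end{proof}

Put $N_1=L(r+1)$.

\begin{proposition}\label{one_parameter}
Let $P$ be a product of $N_1$ non-central classes of $\Gamma$. Let $x\in P$, let $\fa$ be a non-zero ideal, let $0\neq v\in R^n$, and let $Y$ be a proper $K$-subspace of $v^\perp$. Then there are $x'\equiv x\bmod\fa$ and $\eta\in v^\perp\setminus Y$ such that
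\[
x'(1+tv\eta)\in P\quad\text{for all }t\in R.
\]
\end{proposition}

\begin{proof}
Write $P=P_L\cdots P_1$ with $r+1$ classes in each $P_j$. Let $T$ be a finite non-empty set of primes that contains the divisors of $\fa$ and all primes at which some class has positive level. For each $\p\in T$, Lemma~\ref{local_good} gives a good tuple $(x_{1,\p},\dots,x_{L,\p})$ with $x_{j,\p}\in(P_j)_\p$ and with product congruent to $x$ modulo $\fa\OO_\p$. Fix small open neighbourhoods $U_\p\subset(P_L)_\p$ of the $x_{L,\p}$.

Choose $x_j\in P_j$ for $j<L$ very close to the $x_{j,\p}$. Then $w_{L-1}$ and $\psi=\beta_\nu(w_0,\dots,w_{L-1})$ are close to their local counterparts, and in particular $\psi\neq0$. The hyperplane $\ker\psi$ passes close to the local vector $w_L$. As orbit maps are open, each $U_\p$ contains an element mapping $w_{L-1}$ into $\ker\psi$. Lemma~\ref{closing} now gives $x_L\in P_L$, lying in all $U_\p$, with $\psi(x_Lw_{L-1})=0$. The resulting tuple $(w_0,\dots,w_L)$ is special. If the approximations are good enough, then $x'=\gamma_L$ is congruent to $x$ modulo $\fa$, and $\eta\neq0$ by the continuity in Lemma~\ref{relation}.

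Multiply all $\varphi_j$, and hence $\eta$, by a common denominator. For $t\in R$ put $y_j=1+tw_j\varphi_j\in\Gamma$ and $u_j=y_L\cdots y_j$. Lemma~\ref{relation} gives $u_1^{-1}=y_0$. Therefore $P$ contains
\begin{align*}
(u_Lx_Lu_L^{-1})\cdots(u_1x_1u_1^{-1})&=y_Lx_Ly_{L-1}\cdots y_1x_1y_0\\
&=\gamma_L(\gamma_L^{-1}y_L\gamma_L)\cdots(\gamma_0^{-1}y_0\gamma_0)=x'(1+tv\eta).
\end{align*}

Finally, suppose that $\eta\in Y$. Choose $\theta\in v^\perp\setminus Y$ and a vector $v'$ with $\theta(v')=0\neq\eta(v')$, scaled so that $1+v'\theta\in\Gamma(\fa)$. This matrix fixes $v$. Conjugation by it preserves $P$ and the class of $x'$ modulo $\fa$, and it replaces $\eta$ by $\eta-\eta(v')\theta\notin Y$.
\end{proof}

From now on $R$ is not totally imaginary. Put $M=n(n-1)B$ and $N_2=MN_1$, with $B$ as in Lemma~\ref{bg_lemma}.

\begin{proposition}\label{interior}
Let $P$ be a product of $N_2$ non-central classes of $\Gamma$, let $x\in P$ and let $\fa$ be a non-zero ideal. Then there are $x'\equiv x\bmod\fa$ and a non-zero $a\in R$ with $x'\Gamma(a^2R)\subset P$.
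\end{proposition}

\begin{proof}
Write $P=P_M\cdots P_1$ with $N_1$ classes in each $P_j$, and $x=x_M\cdots x_1$ accordingly. Divide the indices into $nB$ runs of $n-1$ consecutive indices. Label the runs cyclically by $e_1,\dots,e_n$, and let $f_j$ be the label of the run containing $j$.

We choose $x'_j$ and $\eta_j$ successively. Put $\delta_{j-1}=x'_{j-1}\cdots x'_1$ and apply Proposition~\ref{one_parameter} to $x_j\in P_j$ and $v_j=\delta_{j-1}f_j$. Choose the subspace $Y$ so that $\theta_j=\eta_j\delta_{j-1}\in f_j^\perp$ lies outside the span of the earlier covectors $\theta_i$ of the same run. Then $x'=\delta_M$ is congruent to $x$ modulo $\fa$, and for all $t_j\in R$ the set $P$ contains
\[
x'_M(1+t_Mv_M\eta_M)\cdots x'_1(1+t_1v_1\eta_1)=x'(1+t_Mf_M\theta_M)\cdots(1+t_1f_1\theta_1).
\]
The $\theta_j$ of a run labelled $e_i$ form a $K$-basis of $e_i^\perp$. Hence there is a non-zero $a\in R$ such that every run labelled $e_i$ can produce each matrix $E_{il}(t)$ with $t\in aR$, including the identity. So $n$ consecutive runs can produce any elementary matrix with off-diagonal entry in $aR$. Lemma~\ref{bg_lemma} finishes the proof.
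\end{proof}

With these propositions in hand, we can prove the main results.

\begin{proof}[Proof of Theorem~\ref{main_thm}]
Put $N=N_2+r+n^2$. This number depends only on $n$ and $B_0$. The implications from (iii) to (ii) and from (ii) to (i) are clear.

We show that (i) implies (ii) whenever $k\geq N_2+r$. Put $P=C_1\cdots C_k$. By Proposition~\ref{local_prop}, each $P_\p$ is a union of congruence classes modulo $\p^{\ell_\p}$. So (i) implies that $g$ lies in the closure of $P$.

Write $P=P'P''$, where $P'$ is the product of the first $N_2$ classes. By Remark~\ref{open} and compactness, the closure of $P''$ is a union of congruence classes modulo some non-zero ideal $\fa$. Choose $x\in P'$ and $y\in P''$ with $g\equiv xy\bmod\fa$. Proposition~\ref{interior} gives $x'\equiv x\bmod\fa$ and $a\neq0$ with $x'\Gamma(a^2R)\subset P'$. Since $x'^{-1}g\equiv y\bmod\fa$, the matrix $x'^{-1}g$ lies in the closure of $P''$. In particular $x'^{-1}g\in\Gamma(a^2R)P''$, and so $g\in P'P''$.

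It remains to show that (ii) implies (iii). By what we just proved, $C_{n^2+1}\cdots C_k$ is a union of cosets of some $\Gamma(\mathfrak b)$. So in a given solution we may conjugate $x_1,\dots,x_{n^2}$ by arbitrary elements of $\Gamma(\mathfrak b)$ and then adjust the remaining factors.

Suppose that a $K$-subalgebra of $M_n(K)$ contains all $\Gamma(\mathfrak b)$-conjugates of some $x_j$. By Zariski density it contains all $\SL_n(K)$-conjugates of $x_j$. These generate $\SL_n(K)$, so the subalgebra is $M_n(K)$. We can therefore choose the conjugates one after another so that each enlarges the algebra generated by its predecessors, until this algebra is $M_n(K)$. This takes at most $n^2$ steps and gives an absolutely irreducible solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main_cor}]
If $k\geq N$, take a solution modulo $\fm$, lift the $y_i$ to $\Gamma$, and apply Theorem~\ref{main_thm} to $w(y_1,y_2,\dots)^{-1}g$. If $h\geq3B$, then $w$ is surjective on $\Gamma$ and \eqref{quadratic} is always solvable. Indeed, each element of $\Gamma$ is a product of $B$ elementary matrices, each elementary matrix is a commutator, and each commutator is a product of three squares.
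\end{proof}

\section{What is left open}

For the rings excluded from Theorem~\ref{main_thm}, congruences do not suffice, however many classes are used.

\begin{proposition}\label{imaginary}
If $R$ is totally imaginary, then there are a non-central class $C$ and an element $g$ of $\Gamma$ with the following property. For every $k\geq r$, the element $g$ lies in $C^k$ modulo every non-zero ideal, but $g\notin C^k$.
\end{proposition}

\begin{proof}
By Theorem~\ref{BMS_thm} there are $a\neq0$ and $g\in\Gamma(aR)\setminus E(aR)$. Let $C$ be the class of $E_{12}(a)$. Then $C^k\subset E(aR)$, so $g\notin C^k$. The level of $C$ at $\p$ is the valuation of $a$. So by Proposition~\ref{local_prop}, the closure of $C^k$ equals the closure of $\Gamma(aR)$, which contains $g$.
\end{proof}

This obstruction is visible in a finite quotient of $\Gamma$, so it does not rule out a local-global principle for the profinite topology. We have not proved one. We expect that it holds, and that it extends to other root systems:

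\begin{conjecture}
Let $\Delta$ be a simply connected Chevalley group with irreducible root system of rank at least two over a ring of $S$-integers. There is an integer $N$ such that every product of at least $N$ non-central conjugacy classes of $\Delta$ is a union of cosets of a subgroup of finite index.
\end{conjecture}

The best value of $N$ in Theorem~\ref{main_thm} is also unknown. A product of fewer than $n$ classes of transvections consists of matrices with eigenvalue $1$, so it contains no congruence coset. Hence at least $n$ classes are needed for the product to be described by a congruence. The bound from our proof is far larger.

\end{document}
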